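\documentclass[11pt, oneside]{amsart}
\usepackage{amsmath,amsthm,amssymb,mathrsfs}
\usepackage{geometry}
\numberwithin{equation}{section}

\newcommand{\Di}{\mathbb D}
\newcommand{\B}{\mathbb B}
\newcommand{\Z}{\mathbb Z}
\newcommand{\Co}{\mathbb C}
\newcommand{\db}{\bar\partial}
\DeclareMathOperator{\diam}{diam}

\newtheorem{Th}{Theorem}[section]
\newtheorem{Lm}[Th]{Lemma}
\newtheorem{Cor}[Th]{Corollary}
\newtheorem{Prop}[Th]{Proposition}
\newtheorem*{Pb}{Problem}
\newtheorem*{Qu}{Question}
\theoremstyle{definition}
\newtheorem{Ex}[Th]{Example}

\begin{document}

\title[Interpolation by Maps into Compact Complex Manifolds]{Interpolation on Separated Sets by Holomorphic Maps into Compact Complex Manifolds}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Every map from a sufficiently separated subset of the hyperbolic disk, or of a strongly pseudoconvex domain, to a compact connected complex manifold $Y$ has a holomorphic extension, with a Lipschitz constant of the optimal order. Thus over these domains the interpolation theorem of Gromov and Eremenko for $Y=\mathbb{CP}^N$ holds for all compact targets, including Kobayashi hyperbolic and nonalgebraic ones. The statement fails for noncompact hyperbolic Riemann surfaces $Y$, and among bounded symmetric domains it characterizes the balls.
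\end{abstract}

\maketitle

\section{Formulation of the Main Results}

\subsection{}
Let $X$ and $Y$ be connected complex manifolds. A set $Z\subset X$ is {\em interpolating for $Y$} if every map $Z\to Y$ is the restriction of a holomorphic map $X\to Y$. Suppose that $X$ carries a complete Hermitian metric. Then $Z$ is {\em $R$-separated} if the distances between its distinct points are at least $R$. We say that the pair $(X,Y)$ {\em admits sparse interpolation} if, for some $R$, all $R$-separated subsets of $X$ are interpolating for $Y$. The essential case is that of a maximal $R$-separated set. Such a set comes within distance $R$ of each point of $X$, so that the number of interpolation conditions is proportional to the volume.

The model result is due to Gromov \cite{Gr} and Eremenko \cite[Thm.\,2.4]{Er}: every map from an $R$-separated subset of $\Co$ to $\mathbb{CP}^N$ extends to a holomorphic map of $\Co$ with Lipschitz constant at most $C(N)/R$. Gromov's $L^2$ method applies also to more general sources of bounded geometry. If no estimate is required, then all closed discrete subsets of a Stein manifold are interpolating for each Oka manifold, see \cite{Fo}. In these theorems the target contains many entire curves. For $X=\Co$ this is unavoidable. Moreover, Gromov conjectured that Lipschitz holomorphic maps of $\Co$ to a projective manifold form a space of positive mean dimension only if the manifold contains a rational curve; a proof is given in the recent preprint \cite{MD}.

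The unit disk $\Di$ with the Poincar\'e metric has many maps to every manifold. In particular, any countable subset of $Y$ lies in the image of a holomorphic disk \cite{Wi}, \cite{FW}, but in these constructions the preimages cannot be assigned in advance. For assigned nodes there are the descriptions of interpolating sequences for bounded functions (Carleson \cite{Ca}), for Bloch functions (B\o e and Nicolau \cite{BN}) and for self-maps of $\Di$ (Menal-Ferrer, Monreal Gal\'an and Nicolau \cite{MMN}). All these sequences satisfy the Blaschke condition, which a maximal separated set never does. Sequences of positive density occur in Seip's theorem \cite{Se}, where the interpolating functions are allowed to grow like a power of $(1-|z|)^{-1}$. Nothing of this kind is available for a compact hyperbolic target, since all holomorphic maps of $\Di$ to it have a common Lipschitz bound.

These results leave open the following question (the formulation is ours).

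\begin{Pb}
Let $X$ be the disk or, more generally, a strongly pseudoconvex or a bounded symmetric domain. Does $(X,Y)$ admit sparse interpolation for every compact $Y$?
\end{Pb}

To our knowledge, the answer was not known even for maps of $\Di$ to a compact Riemann surface of genus two.

\subsection{}
We solve the problem for both classes of domains. Let $\Omega$ be a relatively compact domain with $C^\infty$ strongly pseudoconvex boundary in a Stein manifold of dimension $n$. We write $\Omega=\{\rho>0\}$, where $\rho$ is smooth near $\bar\Omega$, the Levi form $\mathscr L$ of $-\rho$ is positive definite, and $d\rho\ne0$ on $\partial\Omega$. The Levi form of $-\log\rho$,
\begin{equation}\label{metric}
|v|_0^2:=\frac{\mathscr L(v)}{\rho}+\frac{|\partial\rho(v)|^2}{\rho^2},
\end{equation}
is a complete K\"ahler metric on $\Omega$. It is equivalent to the Kobayashi metric, see \cite{Gra}, and for $\Omega=\Di$, $\rho=1-|z|^2$ it is the Poincar\'e metric. Separation, Lipschitz constants and the open balls $B(z,\tau)\subset\Omega$ refer to \eqref{metric}.

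\begin{Th}\label{main}
Let $Y$ be a compact connected Hermitian manifold, $m\in\Z_+$ and $\tau\in(0,1]$. There are $C,\delta>0$ such that the following holds for each $R\ge C$ and each $R$-separated set $Z\subset\Omega$.
\begin{itemize}
\item[(a)] Every map $Z\to Y$ extends to a holomorphic $(C/R)$-Lipschitz map $\Omega\to Y$.\smallskip
\item[(b)] More generally, let $\phi_z:B(z,\tau)\to Y$, $z\in Z$, be holomorphic maps whose images have diameters at most $\delta/R$. Then there is a holomorphic $(C/R)$-Lipschitz map $\Omega\to Y$ having at each $z\in Z$ the same $m$-jet as $\phi_z$.
\end{itemize}
\end{Th}

Two-point sets show that the order $1/R$ cannot be improved. No condition is imposed on the curvature, the fundamental group or the algebraic dimension of $Y$.

For Riemann surfaces the proof determines the required separation up to an absolute factor.

\begin{Cor}\label{surf}
Let $Y$ be a compact Riemann surface of genus at least two with the metric induced from $\Di$ by the universal covering. Let $R(Y)$ be the infimum of those $R$ for which all $R$-separated subsets of $\Di$ are interpolating for $Y$. Then, with an absolute constant $C$,
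\[
\diam Y\le R(Y)\le C\diam Y.
\]
\end{Cor}

Forn\ae ss and Stout \cite{FS} proved that every connected complex manifold is a holomorphic image of the ball of the same dimension. For compact manifolds, part (b) of the theorem makes the surjectivity uniform.

\begin{Cor}\label{onto}
If $Y$ is compact, connected and $\dim Y\le n$, then there are $R'>0$ and a Lipschitz holomorphic map $f:\Omega\to Y$ such that $f(B(z,R'))=Y$ for all $z\in\Omega$.
\end{Cor}

The next result settles the second half of the problem. It also shows that compactness of the target cannot be omitted from Theorem \ref{main}.

\begin{Th}\label{conv}\leavevmode
\begin{itemize}
\item[(a)] Let $X$ be a bounded symmetric domain with the Bergman metric. If $X$ has rank one, i.e., is a ball, then $(X,Y)$ admits sparse interpolation for all compact $Y$. If the rank is at least two, this fails for every compact Riemann surface $Y$ of genus at least two.\smallskip
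\item[(b)] Let $Y$ be a Riemann surface. Then $(\Di,Y)$ admits sparse interpolation if and only if $Y$ is compact or is biholomorphic to $\Co$ or $\Co^*$.
\end{itemize}
\end{Th}

\begin{Ex}
Let $W\subset\Di$ be a maximal $R$-separated set with $R$ large. For $Y=\Co/(\Z+i\Z)$ Theorem \ref{main} says that the values on $W$ of a function with Bloch seminorm $O(1/R)$ can be prescribed arbitrarily modulo Gaussian integers. The values themselves cannot be prescribed: by Jensen's formula, a Bloch function vanishing at all points of $W$ but one is identically zero.

For a compact quotient $Y=\Di/\Gamma$ we obtain nonconstant holomorphic self-maps of $\Di$ sending all points of $W$ but one into a single $\Gamma$-orbit. As shown in Section~4, such a map is an inner function. So even for data taking two nearby values, the solution is never a small perturbation of a constant.
\end{Ex}

To prove Theorem \ref{main}, we start with a constant map on a domain slightly larger than $\Omega$ and shrink this domain in a sequence of steps. At each step the map is deformed by a fixed small amount near the current boundary. The increase of the metric caused by shrinking compensates for the increase of the derivative, so the Lipschitz bound is the same at all steps. A point of $Z$ is close to the current boundary during many consecutive steps, and these are used to carry its image to the required position.

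The analytic tools for a single step are of a known type. Uniform estimates are derived from $L^2$ estimates as in \cite{Gr}, with weights in the manner of Agmon and of Donnelly and Fefferman \cite{DF}. Linear interpolation is reduced to the $\db$-equation as in \cite{BO}. Sections are integrated to maps by Kodaira's power series method \cite{Ko}; deformations with uniform bounds of maps $\Co\to\mathbb{CP}^N$ were constructed by Tsukamoto \cite{Ts}.

Theorems \ref{main} and \ref{conv} suggest a further question.

\begin{Qu}
Does Theorem \ref{main}\,(a) hold for smoothly bounded pseudoconvex domains of finite type with the Bergman metric?
\end{Qu}

\section{Deformations of Lipschitz Holomorphic Maps}

In this section and in Section 3.1, $M$ is a connected unbranched covering of a compact Hermitian manifold $M_0$, with the lifted metric and the distance $d_M$. Positive constants denoted by $C,c,C_1,\dots$ depend only on $\Omega$, $\rho$, $M_0$, $m$ and $\tau$. By $\B_t$ we denote the open Euclidean ball of radius $t$ about $0\in\Co^n$.

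\subsection{Charts}
Choose a finite holomorphic atlas $\{\kappa_\alpha\}$ of $M_0$ and a subordinate partition of unity $\{\chi_\alpha\}$. For $x$ close to $y$ set
\[
\ell_y(x):=\sum_\alpha\chi_\alpha(y)\,(d\kappa_\alpha(y))^{-1}\bigl(\kappa_\alpha(x)-\kappa_\alpha(y)\bigr)\in T_yM_0 .
\]
This expression is smooth in $(y,x)$ and holomorphic in $x$, and $\ell_y(y)=0$, $d\ell_y(y)={\rm id}$. We lift these maps to $M$. By compactness of $M_0$ there is $r_0>0$ such that each $\ell_y$, $y\in M$, is a $2$-bi-Lipschitz chart on the ball of radius $4r_0$ about $y$, whose image contains $\{\xi\in T_yM:|\xi|\le r_0\}$. We write $e(y,\xi):=\ell_y^{-1}(\xi)$.

Multiplication of $\rho$ by a positive constant does not change \eqref{metric}, so we assume that $\rho\le1$. Shrinking the domain of $\rho$, fix $\sigma\in(0,1]$ such that $\{\rho\ge-3\sigma\}$ is compact and $d\rho\neq0$ on $\{|\rho|\le3\sigma\}$. For $0\le s\le\sigma$ put
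\[
\rho_s:=\rho+s,\qquad \Omega_s:=\{\rho_s>0\},\qquad
|v|_s^2:=\frac{\mathscr L(v)}{\rho_s}+\frac{|\partial\rho(v)|^2}{\rho_s^2},
\]
and let $d_s$ be the corresponding distance on $\Omega_s$. The function $\log\rho_s$ is $2$-Lipschitz with respect to $d_s$; hence this K\"ahler metric is complete. For $0\le t\le s$ we have
\begin{equation}\label{comp}
\Bigl(\frac{\rho_s}{\rho_t}\Bigr)^{1/2}|v|_s\le|v|_t\le\frac{\rho_s}{\rho_t}\,|v|_s\quad{\rm on}\quad\Omega_t .
\end{equation}

The following lemma is a version of the bounded geometry property of Cheng and Yau \cite{CY}.

\begin{Lm}\label{charts}
The curvature of $(\Omega_s,|\cdot|_s)$ is bounded uniformly in $s$. There is $r>0$, $r\le\min(r_0/4,1/10)$, such that for all $s\in[0,\sigma]$ and $z\in\Omega_s$ there is a holomorphic embedding $A=A_{s,z}:\B_{2r}\to\Omega_s$, $A(0)=z$, with the following properties.
\begin{itemize}
\item[(1)] $dA(0)$ is an isometry, and $\frac12|v|\le|dA(v)|_s\le2|v|$ on $\B_{2r}$.\smallskip
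\item[(2)] The function $\mu:=(\rho_s\circ A)/\rho_s(z)$ satisfies $\frac34\le\mu\le\frac43$ and $|\mu(\zeta)-1|\le C|\zeta|$.\smallskip
\item[(3)] $\mu(\zeta)\,|e^{q(\zeta)}|\le e^{-|\zeta|^2/2}$ on $\B_{2r}$ for a holomorphic polynomial $q$ with $|q(\zeta)|\le C|\zeta|$ there.
\end{itemize}
\end{Lm}

\begin{proof}
Cover $\{\rho\ge-\sigma\}$ by finitely many relatively compact coordinate charts, so that each point is the center of a coordinate ball of a fixed radius in one of them. In such a chart let $A$ be an affine map with $A(0)=z$ and isometric $dA(0)$. Then
\[
\mathscr L(dA(v))\le\rho_s(z)|v|^2\quad{\rm and}\quad|\partial\rho(dA(v))|\le\rho_s(z)|v|\quad{\rm at}\ z .
\]
Hence $\mu$ is defined on a ball of a fixed radius, $\mu(0)=1$, $|d\mu(0)|\le2$, and the derivatives of $\mu$ of each order $k\ge2$ are $O(\rho_s(z)^{k/2-1})=O(1)$. The pullback of the metric is the Levi form of $-\log\mu$ and is Euclidean at $0$. This gives the curvature bound and, for small $r$, properties (1) and (2). Finally, $-\log\mu={\rm Re}\,q+|\zeta|^2+O(|\zeta|^3)$, where $q$ is a holomorphic polynomial of degree at most two with bounded coefficients and $q(0)=0$. This gives (3).
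\end{proof}

We set $U_s(z):=A_{s,z}(\B_{2r})$. This set lies within $d_s$-distance $4r$ of $z$. For $s>0$ we also set
\[
\theta=\theta_s:=\frac{s}{2\rho_s},\quad\text{so that}\quad\Omega_{s/2}=\{\theta<1\}.
\]
By property (2), $U_s(z)\subset\Omega_{s/2}$ whenever $z\in\Omega_{s/4}$.

The purpose of this section is to prove the following result.

\begin{Th}\label{step}
There are constants $a\ge1$ and $\varepsilon>0$ with the following property. Let $s\in(0,\sigma]$, $\lambda\in(0,1]$, and let $f:\Omega_s\to M$ be holomorphic and $\lambda$-Lipschitz with respect to $d_s$. Let $S\subset\Omega$ be finite and $1$-separated with respect to $d_s$, and let $\psi_z:U_s(z)\to M$, $z\in S$, be holomorphic maps such that
\begin{equation}\label{close}
d_M(\psi_z,f)\le\varepsilon\lambda\,\theta_s(z)^a\quad{\rm on}\quad U_s(z).
\end{equation}
Then there is a holomorphic map $g:\Omega_{s/4}\to M$ which is $\lambda$-Lipschitz with respect to $d_{s/4}$ and has at each $z\in S$ the same $m$-jet as $\psi_z$.
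\end{Th}

\subsection{Auxiliary Results}
Fix $s$, $f$ and $S$ as in the theorem and let $E:=f^*TM$. Since $f$ is $1$-Lipschitz, the curvature of $E$ is bounded by a constant. The differential of $\ell_{f(z)}$ gives a holomorphic trivialization $E|_{U_s(z)}\cong U_s(z)\times E_z$ which distorts norms at most by the factor $2$. For an $E$-valued form $u$ on $\Omega_s$ and $b\ge1$ put
\[
\|u\|_b:=\sup_{\Omega_s}|u|\,\theta^{-b}.
\]
Let $\mathscr C_b$ be the space of smooth forms $u$ for which $|u|\theta^{-b}$ is both bounded and square integrable. Pointwise norms and volumes are taken with respect to $|\cdot|_s$.

It will be important that the constant in the next lemma does not depend on $b$.

\begin{Lm}\label{dbar}
There is a constant $b_0$ such that for each $b\ge b_0$ there is a linear operator $T_b$ from $\db$-closed $(0,1)$-forms in $\mathscr C_b$ to sections in $\mathscr C_b$ satisfying
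\[
\db\, T_bh=h,\qquad\|T_bh\|_b\le Cb^{-1/2}\|h\|_b .
\]
\end{Lm}

\begin{proof}
Equip $E$ with the norm $|\cdot|\,\theta^{-b}$, and let $\|\cdot\|$ and $\db^*$ be the resulting $L^2$ norm and adjoint. The weight adds to the curvature of $E$ the Levi form of $-2b\log\rho_s$. Since the original curvatures of $E$ and $\Omega_s$ are bounded and the metric is complete, for large $b$ the Bochner--Kodaira--Nakano inequality gives
\begin{equation}\label{bkn}
\beta\|\alpha\|\le\|\db\alpha\|+\|\db^*\alpha\|,\qquad\beta:=c\sqrt b,
\end{equation}
for all $(0,1)$-forms $\alpha$ in the domains of both operators, see \cite[Ch.\,VIII]{De}. Consequently, the range of $\db$ on sections is the closed subspace of all $\db$-closed square integrable $(0,1)$-forms. Let $u=T_bh$ be the solution of $\db u=h$ of minimal norm. It is smooth, depends linearly on $h$, and equals $\db^*\alpha$ for some $\alpha$ with $\db\alpha=0$.

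Fix $z\in\Omega_s$ and set $w:=\exp(-c'\beta\,d_s(z,\cdot))$, where the constant $c'$ is chosen so that $|\db w|\le\beta w/10$. Multiplication by the bounded Lipschitz function $w$ preserves the domains of $\db$ and $\db^*$. Applying \eqref{bkn} to $w\alpha$ we get $\beta\|w\alpha\|\le\|wu\|+\frac\beta5\|w\alpha\|$, i.e., $\|w\alpha\|\le\frac5{4\beta}\|wu\|$. Therefore
\[
\|wu\|^2=\langle\db(w^2u),\alpha\rangle\le\Bigl(\|wh\|+\frac\beta5\|wu\|\Bigr)\|w\alpha\|
\le\frac{5}{4\beta}\|wh\|\,\|wu\|+\frac14\|wu\|^2 .
\]
By Bishop's comparison theorem, balls of radius $t$ in $\Omega_s$ have volume at most $Ct^{2n}e^{Ct}$. Hence $\int w^2\le Cb^{-n}$ for large $b$, and
\begin{equation}\label{agmon}
\|wu\|\le\frac5{3\beta}\|wh\|\le Cb^{-(n+1)/2}\|h\|_b .
\end{equation}

Smooth functions $F$ on $\B_t$ satisfy
\[
|F(0)|\le C\Bigl(t^{-n}\|F\|_{L^2(\B_t)}+t\sup_{\B_t}|\db F|\Bigr),
\]
see \cite[Lm.\,15.1.8]{Ho}. We apply this with $t=b^{-1/2}\le r$ to $u$ written in the chart $A_{s,z}$ and the above trivialization. On $A_{s,z}(\B_t)$ the functions $w$ and $(\theta/\theta(z))^b$ lie between positive constants. So \eqref{agmon} yields $|u(z)|\theta(z)^{-b}\le Cb^{-1/2}\|h\|_b$.
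\end{proof}

For $z\in S$ let $P_z$ be the space of $E_z$-valued holomorphic polynomials on $\Co^n$ of degree at most $m$, with the supremum norm over $\B_{2r}$. If $\xi$ is a section of $E$ holomorphic near $z$, we denote by $J_z\xi\in P_z$ its Taylor polynomial in the chart $A_{s,z}$ and the above trivialization. Likewise, for a holomorphic map $g$ to $M$ with $g(z)$ in the domain of $\ell_{f(z)}$, we denote by $J_zg\in P_z$ the Taylor polynomial of $\ell_{f(z)}\circ g\circ A_{s,z}$. For a given $a$ we equip $P:=\prod_{z\in S}P_z$ with the norm
\[
\|p\|:=\max_{z\in S}\|p_z\|\,\theta(z)^{-a}
\]
and write $J:=(J_z)_{z\in S}$.

\begin{Lm}\label{lin}
There is a constant $a\ge b_0$ for which there exists a linear operator $H$ from $P$ to holomorphic sections in $\mathscr C_a$ such that $JHp=p$ and $\|Hp\|_a\le C\|p\|$.
\end{Lm}

\begin{proof}
Let $a\ge\max(b_0,1/r)$; until it is fixed, constants do not depend on $a$. Choose a smooth function $\chi$ with compact support in $\B_{2r}$ equal to $1$ on $\B_r$. Given $p\in P$ and $z\in S$, take $q$ from Lemma \ref{charts} and let $\tilde p_z\in P_z$ be the Taylor polynomial of $e^{-aq}p_z$. The Cauchy estimates on $\B_{1/a}$ give $\|\tilde p_z\|\le Ca^m\|p_z\|$.

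The sets $U_s(z)$, $z\in S$, are disjoint. Let $v$ be the section of $E$ represented by $\chi e^{aq}\tilde p_z$ on each $U_s(z)$ and equal to $0$ elsewhere. Then $Jv=p$. Since $\theta^{-a}=\theta(z)^{-a}\mu^a$ on $U_s(z)$, property (3) implies that
\[
\|v\|_a\le Ca^m\|p\|,\qquad\|\db v\|_a\le Ca^me^{-ar^2/2}\|p\| .
\]
The section $H_0p:=v-T_a\db v$ is holomorphic. Also, $T_a\db v$ is holomorphic on each $A_{s,z}(\B_r)$. Hence Lemma \ref{dbar} and the Cauchy estimates on $\B_{1/a}$ give
\[
\|JH_0p-p\|\le Ca^{2m}e^{-ar^2/2}\|p\| .
\]
Fix $a$ for which the coefficient on the right is at most $\frac12$ and set $H:=H_0(JH_0)^{-1}$.
\end{proof}

\subsection{Proof of Theorem \ref{step}}
\begin{proof}
We look for $g$ in the form $g=e(f,\xi)$, where $\xi$ is a smooth section of $E$ with $|\xi|<r_0$. In holomorphic coordinates on $M$ the map $e(y,\xi)=y+\xi+O(|\xi|^2)$ is holomorphic in $\xi$. Hence
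\begin{equation}\label{eq}
\db g=e_\xi(f,\xi)\bigl(\db\xi-Q(\xi)\bigr),\qquad
Q(\xi):=-e_\xi(f,\xi)^{-1}\,e_{\bar y}(f,\xi)\,\overline{\partial f},
\end{equation}
where the subscripts denote partial derivatives. The first identity shows that the $E$-valued $(0,1)$-form $Q(\xi)$ does not depend on the coordinates. On each fibre $Q$ is holomorphic in $\xi$ and vanishes to the second order at $0$. It is bounded by a constant for $|\xi|\le r_0$ because $f$ is $1$-Lipschitz. Thus
\[
Q(\xi)=\sum_{j\ge2}Q_j(\xi,\dots,\xi),
\]
where $Q_j$ are smooth fields of symmetric $j$-linear maps of norms at most $C_1^j$.\smallskip

First, we construct solutions of the equation $\db\xi=Q(\xi)$ on $\Omega_{s/2}$. Given $p\in P$, put $\xi_1:=Hp$ and, for $k\ge2$,
\[
h_k:=\sum_{j=2}^k\ \sum_{k_1+\dots+k_j=k}Q_j(\xi_{k_1},\dots,\xi_{k_j}),\qquad\xi_k:=T_{ka}h_k .
\]
Let us check that this recursion makes sense. If $\xi_i\in\mathscr C_{ia}$ are defined for $i<k$, then $h_k\in\mathscr C_{ka}$. Near a given point and for small $t\in\Co$, consider $g_t:=e(f,\sum_{i<k}t^i\xi_i)$ in local coordinates. It is smooth and depends holomorphically on $t$. By \eqref{eq} and the preceding equations of the recursion, $\db g_t=-t^kh_k+O(t^{k+1})$. So $-h_k$ is obtained by applying $\db$ to the coefficient of $t^k$ in $g_t$. In particular, $\db h_k=0$ and $\xi_k\in\mathscr C_{ka}$ is defined.

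Let $X_k:=\sum_{i\le k}\|\xi_i\|_{ia}$. By Lemmas \ref{dbar} and \ref{lin},
\[
X_1\le C\|p\|,\qquad X_k\le X_1+C\sum_{j\ge2}(C_1X_{k-1})^j .
\]
If $\|p\|\le2\varepsilon_1$ for a small constant $\varepsilon_1$, then by induction $X_k\le2X_1$ and $X_k-X_1\le C\|p\|^2$ for all $k$. Since $\theta<1$ on $\Omega_{s/2}$, the series $\xi:=\sum\xi_k$ converges uniformly there, and
\begin{equation}\label{size}
|\xi|\le C\|p\|\,\theta^a,\qquad|\xi-Hp|\le C\|p\|^2\theta^a\quad{\rm on}\quad\Omega_{s/2}.
\end{equation}
The same bounds show that $\sum h_k$ converges uniformly on $\Omega_{s/2}$ to $Q(\xi)$. Thus $\db\xi=Q(\xi)$ in the sense of distributions, and $\xi$ is smooth by elliptic regularity. By \eqref{eq} the map $g_p:=e(f,\xi)$ is holomorphic on $\Omega_{s/2}$. As $\xi_k$ is a homogeneous polynomial of degree $k$ in $p$, we have $\|\xi_k\|_{ka}\le C2^{-k}$ for $\|p\|\le\varepsilon_1$. Hence $g_p$ depends continuously on such $p$ in the uniform topology.\smallskip

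Next, we choose $p$. For $z\in\Omega_{s/4}$ and $\ell:=\ell_{f(z)}$ we have
\begin{equation}\label{diff}
\ell\circ g_p-\ell\circ f=d\ell(\xi)+O(|\xi|^2)\quad{\rm and}\quad\theta\le\mbox{$\frac43$}\,\theta(z)\quad{\rm on}\quad U_s(z).
\end{equation}
By \eqref{size}, \eqref{diff} and the Cauchy estimates, the continuous map $\Psi(p):=Jg_p-Jf$ satisfies $\|\Psi(p)-p\|\le C\|p\|^2$. By \eqref{close}, the element $p^*:=(J_z\psi_z-J_zf)_{z\in S}$ of $P$ has norm at most $C\varepsilon\lambda$. If $\varepsilon$ is small, the map $p\mapsto p^*+p-\Psi(p)$ sends the ball $\{\|p\|\le2\|p^*\|\}$ of the finite-dimensional space $P$ into itself. Let $p$ be a fixed point given by Brouwer's theorem and let $g:=g_p$. Then $\Psi(p)=p^*$, so $g$ has the required jets.\smallskip

Finally, we estimate $dg$ at a point $z\in\Omega_{s/4}$. By \eqref{size} and \eqref{diff},
\[
|\ell\circ g-\ell\circ f|\le C\varepsilon\lambda\,\theta(z)\quad{\rm on}\quad U_s(z).
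\]
Since $d\ell$ is the identity at $f(z)$, the Cauchy estimates give $|d(\ell\circ g)(v)|\le\lambda(1+C\varepsilon\theta(z))|v|_s$ for tangent vectors $v$ at $z$. The differential of $\ell^{-1}$ at $\ell(g(z))$ has norm at most $1+C\varepsilon\theta(z)$. Therefore
\[
|dg(v)|\le\lambda\bigl(1+C_2\,\varepsilon\theta(z)\bigr)|v|_s .
\]
But $\rho_{s/4}=(1-\frac32\theta)\rho_s$, so \eqref{comp} gives $|v|_{s/4}\ge(1+\frac34\theta(z))|v|_s$. If $C_2\varepsilon\le\frac34$, then $|dg(v)|\le\lambda|v|_{s/4}$, as required.
\end{proof}

\section{Proofs of Theorem \ref{main} and Corollaries \ref{surf}, \ref{onto}}

\subsection{Interpolation on Finite Sets}
We begin by comparing the distances $d_0$ and $d_s$.

\begin{Lm}\label{dist}
Let $0<t\le s\le\sigma$ and let $z,w\in\Omega$ satisfy $\rho(z),\rho(w)\ge t$. Then
\begin{itemize}
\item[(1)] $d_0(z,w)\le C(1+\log(\sigma/t))$;\smallskip
\item[(2)] if $d_s(z,w)<1$, then $d_0(z,w)\le C(1+\log(s/t))$.
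\end{itemize}
\end{Lm}

\begin{proof}
Choose a smooth compactly supported real vector field $V$ with $V\rho\ge0$ everywhere and $V\rho=1$ on $\{-\sigma\le\rho\le2\sigma\}$. Let $\Phi_u$ be its flow. Considering separately the cases $\rho\le\sigma$ and $\rho>\sigma$, we see that $\rho\circ\Phi_u\ge\rho_u/2$ on $\Omega_u$ for $0\le u\le\sigma$. Since $|V|_0\le C/\rho$,
\begin{equation}\label{flow}
d_0(z,\Phi_s(z))\le C\int_0^s\frac{du}{t+u}\le C\bigl(1+\log(s/t)\bigr),
\end{equation}
and similarly for $w$. The set $\Phi_\sigma(\Omega)$ is relatively compact in $\Omega$. So \eqref{flow} with $s=\sigma$ gives (1).

For (2), join $z$ to $w$ by a curve $\gamma$ of $d_s$-length less than $1$. On this curve $\rho_s\ge e^{-2}s$. Also, $d\Phi_s$ is bounded and $\Phi_s^*\partial\rho-\partial\rho=O(s)$ with respect to $\mathscr L$. Thus along $\gamma$
\[
|d\Phi_s(v)|_0\le C\left(\frac{\mathscr L(v)^{1/2}}{\rho_s^{1/2}}+\frac{|\partial\rho(v)|+s\mathscr L(v)^{1/2}}{\rho_s}\right)\le C|v|_s .
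\]
Hence $d_0(\Phi_s(z),\Phi_s(w))\le C$, and (2) follows from \eqref{flow}.
\end{proof}

A subset of $M$ is called {\em $D$-dense} if it meets every closed ball of radius $D$.

\begin{Prop}\label{fin}
There are constants $C_0,\delta_0>0$ with the following property. Let $D>0$, $\lambda\in(0,1]$, and let $Z\subset\Omega$ be a finite $C_0(1+D/\lambda)$-separated set. For each $z\in Z$ let $\mathscr F_z$ be a family of holomorphic maps $B(z,\tau)\to M$ with images of diameters at most $\delta_0\lambda$, such that $\{\phi(z):\phi\in\mathscr F_z\}$ is $D$-dense. Then there is a holomorphic $\lambda$-Lipschitz map $\Omega\to M$ having at each $z\in Z$ the same $m$-jet as some $\phi_z\in\mathscr F_z$.
\end{Prop}

\begin{proof}
With $a$ and $\varepsilon\le1$ from Theorem \ref{step}, put
\[
\eta:=\frac\varepsilon3\Bigl(\frac\sigma4\Bigr)^a,\qquad K:=\frac{24}{\eta^2},\qquad s_k:=\sigma K^{-k},\qquad N:=\Bigl\lceil\frac{D}{\eta\lambda}\Bigr\rceil .
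\]
Note that $\eta$ and $K$ do not depend on $D$ and $\lambda$. For $z\in Z$ let $k(z)$ be the least $k\ge0$ such that $\rho(z)>s_{k+1}$. Then $\rho(z)\le s_k$ for $1\le k\le k(z)$. Together with $\rho\le1$ this gives
\begin{equation}\label{theta}
\theta_{s_k}(z)\ge\sigma/4\quad{\rm for}\quad0\le k\le k(z).
\end{equation}
We call $z$ {\em active} at stage $k\ge0$ if $k(z)-N\le k\le k(z)$, and {\em finished} if $k>k(z)$. Let $S_k$ be the set of points which are active or finished at stage $k$.

On $S_k$ we have $\rho>s_kK^{-N-1}$, and at points with $k(z)<N$ we have $\rho>\sigma K^{-N}$. Since $(N+1)\log K\le C(1+D/\lambda)$, Lemma \ref{dist} allows us to choose $C_0$ so that
\begin{itemize}
\item[(i)] each $S_k$ is $1$-separated with respect to $d_{s_k}$;\smallskip
\item[(ii)] at most one point $z_0\in Z$ satisfies $k(z_0)<N$.
\end{itemize}

We construct holomorphic maps $f_k:\Omega_{s_k/4}\to M$, $k\ge0$, which are $\lambda$-Lipschitz with respect to $d_{s_k/4}$, starting from a constant map $f_{-1}$. Along the way we select the maps $\phi_z$ and intermediate values $y_k(z)\in M$ as follows.

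If $z_0$ exists, take any $\phi_{z_0}\in\mathscr F_{z_0}$, and let $f_{-1}$ and all $y_k(z_0)$, $k\ge-1$, be equal to $\phi_{z_0}(z_0)$. Otherwise the constant $f_{-1}$ is arbitrary. Every other $z\in Z$ becomes active at the stage $j:=k(z)-N\ge0$. At the beginning of this stage we choose $\phi_z\in\mathscr F_z$ with $d_M(\phi_z(z),f_{j-1}(z))\le D$. Subdividing a shortest geodesic, we obtain points $y_k(z)$, $j-1\le k\le k(z)$, such that
\[
y_{j-1}(z)=f_{j-1}(z),\qquad y_{k(z)}(z)=\phi_z(z),\qquad d_M(y_{k-1}(z),y_k(z))\le\eta\lambda .
\]
The map $f_k$ will satisfy
\begin{itemize}
\item[($*$)] {\em $f_k(z)=y_k(z)$ if $z$ is active at stage $k$, and $f_k$ has the same $m$-jet at $z$ as $\phi_z$ if $k\ge k(z)$.}
\end{itemize}

Suppose that $f_{k-1}$ is constructed. Let $s:=s_k$ and $f:=f_{k-1}|_{\Omega_s}$. By \eqref{comp}, $f$ is $\lambda$-Lipschitz with respect to $d_s$. If $z$ is active, then $f(z)=y_{k-1}(z)$, and we claim that
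\begin{equation}\label{osc}
d_M(f,f(z))\le\eta\lambda\quad{\rm on}\quad U_s(z).
\end{equation}
For $k=0$ the map $f$ is constant. For $k\ge1$ we have $\rho(z)\le s$. Hence on $U_s(z)$ we have $\rho_s\le3s$ and $\rho_{Ks/4}\ge Ks/8$. Since $s_{k-1}=Ks$, \eqref{comp} gives there
\[
|df(v)|\le\lambda|v|_{Ks/4}\le\lambda(24/K)^{1/2}|v|_s=\eta\lambda|v|_s .
\]
As $4r<1$, this proves \eqref{osc}.

Now we define $\psi_z$ for $z\in S_k$. If $z$ is finished, let $\psi_z:=f|_{U_s(z)}$. If $z$ is active and $k<k(z)$, let $\psi_z$ be the constant $y_k(z)$. It remains to treat the case $k=k(z)$. Here $\rho_s(z)\le(K+1)\rho(z)$. By Lemma \ref{charts} and \eqref{comp}, there is a constant $t\in(0,r)$ such that $\rho\ge\rho(z)/2$ on $A_{s,z}(\B_t)$ and $A_{s,z}(\B_t)\subset B(z,\tau)$. Put $y:=y_k(z)=\phi_z(z)$ and let $\Pi$ be the Taylor polynomial of degree $m$ of $\ell_y\circ\phi_z\circ A_{s,z}$. By the Cauchy estimates, $|\Pi|\le Ct^{-m}\delta_0\lambda$ on $\B_{2r}$. We fix $\delta_0$ so small that the map
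\[
\psi_z:=\ell_y^{-1}\circ\Pi\circ A_{s,z}^{-1}
\]
is defined on $U_s(z)$ and stays within distance $\eta\lambda$ of $y$. It has the same $m$-jet at $z$ as $\phi_z$.

For every active $z$, by \eqref{osc} and \eqref{theta} we obtain on $U_s(z)$
\[
d_M(\psi_z,f)\le d_M(\psi_z,y_k(z))+d_M(y_k(z),y_{k-1}(z))+d_M(f(z),f)\le3\eta\lambda\le\varepsilon\lambda\,\theta_s(z)^a .
\]
In view of (i), Theorem \ref{step} applies and yields a map $f_k$ satisfying ($*$).

For $k=\max_{z\in Z}k(z)$ the restriction $f_k|_\Omega$ has the required jets, and it is $\lambda$-Lipschitz with respect to $d_0$ by \eqref{comp}.
\end{proof}

\subsection{Proof of Theorem \ref{main}}
\begin{proof}
Part (a) is the case of constant maps $\phi_z$ in (b). To prove (b), assume that $Y$ is not a point and take $M=M_0=Y$,
\[
D:=\diam Y,\qquad C:=C_0(1+D),\qquad\delta:=\delta_0C,\qquad\lambda:=C/R\le1 .
\]
Then $R\ge C_0(1+D/\lambda)$ and $\delta/R=\delta_0\lambda$. Proposition \ref{fin} with $\mathscr F_z=\{\phi_z\}$ gives a $\lambda$-Lipschitz solution for each finite subset of $Z$. The set $Z$ is at most countable; exhaust it by finite subsets. Since $Y$ is compact, by the Arzel\`a--Ascoli theorem a subsequence of the corresponding solutions converges locally uniformly. The limit is holomorphic, $\lambda$-Lipschitz and has all the prescribed jets.
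\end{proof}

\subsection{Proof of Corollary \ref{surf}}
\begin{proof}
By the Schwarz--Pick lemma, two points of $\Di$ at distance less than $\diam Y$ do not form an interpolating set. This gives the lower bound.

For the upper bound, regard $M=\Di$ as the covering of one fixed surface $M_0$ of genus two, and let $\Omega=\Di$, $m=0$, $\tau=1$. Then $C_0$ is an absolute constant. The fibres of the universal covering $\pi:\Di\to Y$ are $D$-dense for $D=\diam Y$. Let $Z$ be $C_0(1+D)$-separated and $h:Z\to Y$. Apply Proposition \ref{fin} to finite subsets of $Z$, with $\lambda=1$ and with $\mathscr F_z$ consisting of the constant maps to $\pi^{-1}(h(z))$. Composing the solutions with $\pi$ and passing to the limit as above, we obtain a holomorphic extension of $h$. So $R(Y)\le C_0(1+\diam Y)$. By the Gauss--Bonnet formula the area of $Y$, and hence its diameter, is bounded below by a positive absolute constant. The result follows.
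\end{proof}

\subsection{Proof of Corollary \ref{onto}}
\begin{proof}
Fix a Hermitian metric on $Y$. We use Theorem \ref{main}\,(b) with $m=1$, $\tau=r$ and $R=C$. By Lemma \ref{charts}, $B(z,r)\subset U_0(z)$. For $y\in Y$ choose a linear map $\pi_y:\Co^n\to T_yY$ which is the composite of an orthogonal projection and a surjective isometry, and set
\[
\phi_{z,y}:=\ell_y^{-1}\circ(\delta'\pi_y)\circ A_{0,z}^{-1}.
\]
For a small constant $\delta'>0$ these maps have images of diameters at most $\delta/R$.

Suppose that a holomorphic $1$-Lipschitz map $f$ has the same $1$-jet at $z$ as $\phi_{z,y}$. Then $\ell_y\circ f\circ A_{0,z}$ is bounded by a constant on $\B_{2r}$, vanishes at $0$ and has differential $\delta'\pi_y$ there. By the Cauchy estimates and the inverse function theorem, $f(U_0(z))$ contains the ball of radius $c$ about $y$, where $c$ does not depend on $z$, $y$ and $f$.

Cover $Y$ by balls of radius $c$ with centers $y_1,\dots,y_N$, and let $W\subset\Omega$ be a maximal $(2N+1)R$-separated set. Since $\Omega$ is connected and unbounded, for each $w\in W$ there are points $w_1,\dots,w_N$ with $d_0(w,w_j)=jR$. All these points together form an $R$-separated set. Let $f$ be a holomorphic $1$-Lipschitz map with the $1$-jet of $\phi_{w_j,y_j}$ at each $w_j$. Every ball of radius $R':=(3N+1)R+1$ contains $U_0(w_1),\dots,U_0(w_N)$ for some $w\in W$, and so is mapped by $f$ onto $Y$.
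\end{proof}

\section{Proof of Theorem \ref{conv}}

Given $R>0$, fix a maximal $R$-separated set $W\subset\Di$ containing $0$. Each point of $\Di$ lies within distance $R$ of $W$. Hence each point of $\partial\Di$ is a nontangential limit of points of $W\setminus\{0\}$. We use two classical facts, see \cite[Ch.\,II]{Ga}: a bounded holomorphic function on $\Di$ has nontangential limits almost everywhere, and it is identically zero if these limits vanish on a set of positive measure. Below $y_0,y_1$ are distinct points of $Y$.

\begin{proof}[Proof of Theorem \ref{conv}]
(a) The Bergman metric of the ball is a multiple of \eqref{metric} with $\rho=1-|z|^2$. So the first assertion follows from Theorem \ref{main}.

If the rank of $X$ is at least two, then by the polydisk theorem \cite[Ch.\,5]{Mo} $X$ contains a totally geodesic complex submanifold $\Di^2$, whose metric is a product of multiples of the Poincar\'e metric. As $X$ is simply connected and nonpositively curved, the inclusion preserves distances. It therefore suffices to find, for each $R$, an $R$-separated subset of $\Di^2$ which is not interpolating for $Y$. We take
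\[
Z:=(\{0\}\times W)\cup\{(x,0)\},\quad{\rm where}\quad x\in W\setminus\{0\}.
\]
Suppose that a holomorphic map $f:\Di^2\to Y$ equals $y_1$ at $(0,0)$ and $y_0$ at the remaining points of $Z$. Lift $f$ through the universal covering $\pi:\Di\to Y$ to a map $F:\Di^2\to\Di$, and set $F_0:=F(0,\cdot)$, $F_x:=F(x,\cdot)$.

The function $F_0$ is nonconstant and maps $W\setminus\{0\}$ into the closed discrete subset $\Lambda:=\pi^{-1}(y_0)$ of $\Di$. So its nontangential limits belong to $\Lambda\cup\partial\Di$. Each of the countably many values in $\Lambda$ is the limit only on a set of measure zero. Thus $F_0$ is inner. By the Schwarz--Pick lemma in the first variable, the Poincar\'e distance between $F_0(w)$ and $F_x(w)$ is bounded independently of $w$. Hence $F_x(w)-F_0(w)\to0$ whenever $|F_0(w)|\to1$. It follows that $F_0$ and $F_x$ have the same nontangential limits almost everywhere, and so $F_0=F_x$. This contradicts $f(0,0)\ne f(x,0)$.\medskip

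\noindent(b) For compact $Y$ the assertion follows from Theorem \ref{main}. Every separated subset of $\Di$ is interpolating for $\Co$ and, by exponentiation, for $\Co^*$. Any other $Y$ is an open Riemann surface with a complete hyperbolic metric. Suppose that a holomorphic map $f:\Di\to Y$ equals $y_1$ at $0$ and $y_0$ on $W\setminus\{0\}$. By the Schwarz--Pick lemma, $f(\Di)$ lies within distance $R$ of $\{y_0,y_1\}$ and so is relatively compact. Since $Y$ is Stein, there is a holomorphic function $h$ on $Y$ with $h(y_0)=0$ and $h(y_1)=1$. Then $h\circ f$ is bounded and its nontangential limits vanish almost everywhere, although $h(f(0))=1$. This contradiction shows that $W$ is not interpolating for $Y$, whatever the value of $R$.
\end{proof}

\end{document}
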